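\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem,parskip}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Cost}{\mathtt{Cost}}
\newcommand{\Del}{\mathtt{Del}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Randomized $k$-server with concave costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The randomized $k$-server conjecture predicted a competitive ratio of $\Theta(\log k)$ on every metric space, but the worst case is now known to be $\Theta(\log^2k)$. We show that the second logarithm all but disappears when the cost of a move is a concave power of its length. For every $\alpha<1$ and every finite metric space, if moving a distance $\delta$ costs $\delta^\alpha$, then there is an $O(\log k\log\log k)$-competitive randomized algorithm, where the constant depends only on $\alpha$. We also give a simple explicit $O(\log n)$-competitive algorithm on $n$ points, which is optimal when $n$ is polynomial in $k$. Neither algorithm uses tree embeddings, fractional solutions or rounding. Both follow the minimizer of a work function perturbed by random prices.
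\end{abstract}

\section{Introduction}
For three decades, it was conjectured that randomized $k$-server is no harder than paging, with a competitive ratio of $\Theta(\log k)$ on every metric space. Bubeck, Coester and Rabani~\cite{BCR} confirmed the lower bound for every space with more than $k$ points, but refuted the upper bound by constructing spaces with ratio $\Omega(\log^2k)$. A matching $O(\log^2k)$ bound for all spaces was obtained recently~\cite{OAI}. This settles the worst case, and raises the question of which feature of a metric is responsible for the second logarithm.

In the upper bound, that logarithm is the price of passing to a hierarchically separated tree (HST). There are two basic reasons why a metric can be far from a tree of this kind: it may contain long geodesics, like a path, or it may have high dimension, like an expander. In this paper we show that dimension alone costs almost nothing. Raising all distances to a power $\alpha<1$, say $\alpha=0.99$, destroys geodesics and leaves the dimension unrestricted. We prove that this suffices to restore the conjectured bound, up to a factor $\log\log k$.

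The algorithms are also of a new kind. Coester and Cosson~\cite{CC} observed that modern randomized $k$-server algorithms are implicit and hard to implement, and showed how to discretize and round them efficiently. Our algorithms are integral from the start. The basic one draws a random price for each point and, after each request, moves to the configuration that minimizes the work function plus the prices of the occupied points.

\textit{$k$-server with concave costs.} Let $(M,d)$ be a metric space with $n$ points, where $n>k\ge2$, and let $\alpha\in(0,1)$. Moving a server from $x$ to $y$ costs $c(x,y)=d(x,y)^\alpha$. The function $c$ is again a metric, called the \emph{$\alpha$-snowflake} of $d$. A configuration is a multiset of $k$ points, and $c(C,C')$ is the minimum cost of a matching between two configurations. Starting from $C(0)$, an online algorithm answers each request $\rho(t)\in M$ with a configuration $C(t)$ containing it, and pays $\sum_t c(C(t-1),C(t))$.

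\textit{Competitive analysis.} A randomized algorithm is $\kappa$-competitive if its expected cost on every fixed request sequence is at most $\kappa\cdot\OPT+\kappa_0$. Here $\OPT$ is the optimal offline cost and $\kappa_0$ does not depend on the sequence.

\paragraph{Main result.} On every snowflake, the randomized competitive ratio lies between $\Omega(\log k)$ and $O(\log k\log\log k)$, whatever the number of points and the aspect ratio (Theorem~\ref{th:main}). The main technical step is a stability estimate for the perturbed minimizer (Proposition~\ref{prop:stability}), which charges its movement to the increase of the minimum.

\subsection{Previous work}
The problem was introduced in~\cite{MMS}. The work function algorithm was shown to be $(2k-1)$-competitive in~\cite{KP}, and recently to attain the optimal deterministic ratio $k$~\cite{CKZ}. Randomized $O(\log k)$ bounds were obtained for paging~\cite{FKL} and weighted paging~\cite{BBN}. The first polylogarithmic bound for general finite metrics is due to~\cite{BBMN}. It was improved by~\cite{BCLLM} to $O(\log^2k)$ on HSTs, and hence to $O(\log^2k\log n)$ in general by the embedding of~\cite{FRT}. These two guarantees were made polynomial-time in~\cite{CC}.

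The closest work is~\cite{OAI}. It fixes a distribution over request sequences and tracks the posterior law of an offline optimum. Its allocation theorem loses a factor $O(\log k)$ on a fixed separated tree, and its evolving partitions lose another. We therefore claim no improvement for HSTs, or for metrics that embed into them with constant expected distortion, such as snowflakes of doubling metrics. For general snowflakes, the best previous bound that we know of is $O(\log^2k)$, even when $n=2k$.

Several of our tools are borrowed. Following a perturbed leader is a classical method in online learning~\cite{Han,KV}. The exchange property of work functions and the bound on the extended cost are from~\cite{KP}; the former is a case of M-convexity~\cite{Mur}. Our prices are maxima of exponentially shifted cones, as in~\cite{MPX}, and we telescope ratios of ball masses across scales, as in~\cite{FRT,KLMN}. To remove the dependence on $n$ we use the posterior viewpoint of~\cite{OAI}. The flags of Section~\ref{sec:flags} share several features with the partitions of that paper: tiers with doubling parameters, priority by age, random retirement, and a separate rule for heavy balls (an idea it traces to~\cite{Lee}). Our flags fade like the counters of~\cite{MG}, and are renewed with hysteresis in the spirit of~\cite{CC}.

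\subsection{Preliminaries}
We may assume $\alpha\ge1/2$, since otherwise $c$ is the $\frac12$-snowflake of the metric $d^{2\alpha}$. The notation $\lesssim$ and $O(\cdot)$ hides constants that depend only on $\alpha$, and $\log\log k$ is understood to be at least $1$. We view a configuration as a vector $(C_x)_{x\in M}$ of multiplicities, and write $\ip{\nu}{g}=\sum_x\nu_x\,g(x)$.

\paragraph{Levels.} Distances, lengths of moves and closed balls $B(x,R)$ refer to $d$. Costs and Lipschitz constants refer to $c$. Let $d_{\min}$ and $d_{\max}$ be the extreme nonzero distances, and let $D=d_{\max}^\alpha$. The \emph{levels} are the integers $j$ such that $L_j=2^j$ lies in $[d_{\min}/40,d_{\max}]$. Summing two geometric series gives a constant $K\ge1$, of order $1/(1-\alpha)$, such that
\begin{equation}\label{eq:holder}
\sum_j L_j^\alpha\min\{1,2\delta/L_j\}\le K\delta^\alpha\qquad\text{for all }\delta\ge0.
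\end{equation}
Also $\sum_jL_j^\alpha=O(D)$. For any measure $\nu$ with $\nu_x>0$ and any integers $a<b$, telescoping gives
\begin{equation}\label{eq:telescope}
\sum_j\ln\frac{\nu(B(x,2^bL_j))}{\nu(B(x,2^aL_j))}\le(b-a)\ln\frac{\nu(M)}{\nu_x}.
\end{equation}

\subsection{Why tree embeddings do not suffice}
Snowflakes are not close to trees. Take a bounded-degree expander on $2k$ vertices. In any HST that dominates its snowflake, the clusters at some scale of order $\log^\alpha k$ each contain at most half of the vertices. A constant fraction of the edges is then stretched by $\Omega(\log^\alpha k)$. Multiplying the distortion of an embedding by the ratio of a tree algorithm therefore cannot give a bound below the order $\log^{1+\alpha}k$.

One could instead solve the fractional problem on the metric itself. But the constant-loss rounding schemes used in~\cite{BBMN,CC} need an HST or a line. We avoid both obstacles by using the integrality of the offline problem, which holds on every metric.

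\subsection{Exposition of the results and outline}
\begin{theorem}\label{th:main}
Fix $\alpha\in(0,1)$. On the $\alpha$-snowflake of every finite metric space, there is an $O(\log k\log\log k)$-competitive randomized $k$-server algorithm.
\end{theorem}
By the universal $\Omega(\log k)$ lower bound of~\cite{BCR}, this is optimal up to the factor $\log\log k$ on each individual snowflake. The $\Omega(\log^2k)$ lower bound shows that the hidden constant must diverge as $\alpha\to1$. The theorem covers other economies of scale as well, such as a fixed charge per move plus a power of the distance.
\begin{corollary}
Theorem~\ref{th:main} holds when a move of length $\delta>0$ costs $F(\delta)>0$, provided that $F(\delta)$ is nondecreasing and $F(\delta)/\delta^\alpha$ is nonincreasing.
\end{corollary}
Indeed, $F^{1/\alpha}$ is then subadditive, so $F(d)^{1/\alpha}$ is a metric. Our second theorem gives the exact order $\Theta(\log k)$ when $n$ is polynomial in $k$.
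\begin{theorem}\label{th:static}
Fix $\alpha\in(0,1)$. On every $n$-point $\alpha$-snowflake there is an explicit random function $g\colon M\to\R$ with the following property for every $k$. The algorithm that serves each request by a configuration minimizing $w_t(C)+\ip Cg$, where $w_t$ is the work function, is $O(\log n)$-competitive.
\end{theorem}

The algorithm of Theorem~\ref{th:static} solves one minimum-cost flow problem on $O(nt)$ nodes at time $t$. Unlike~\cite{CC}, we do not bound its running time independently of $t$. Theorem~\ref{th:main} uses the minimax theorem and makes no claim about running time. We do not know whether its factor $\log\log k$ can be removed.

Section~\ref{sec:leader} describes how the perturbed minimizer moves, and Section~\ref{sec:static} proves Theorem~\ref{th:static}. The prices there are tuned to the number of points in each ball. For Theorem~\ref{th:main} we tune them to the expected number of offline servers in each ball, so they must change over time. Section~\ref{sec:flags} shows that an offline solution can afford to pay for all these changes, and Section~\ref{sec:moving} bounds the resulting movement.

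\section{Following the perturbed leader}\label{sec:leader}

\paragraph{Work functions.} We need a slightly wider class than usual. Start from the function $w$ that is $0$ at $C(0)$ and $\infty$ elsewhere. A \emph{work function} is any function, not identically $\infty$, obtained from it by finitely many of these operations.
\begin{itemize}[nosep]
\item \emph{Relaxation} to a set $S$ that supports all configurations of finite value: for $C$ supported in $S$, replace $w(C)$ by $\min_{C'}\big(w(C')+c(C',C)\big)$.
\item \emph{Request} at $x$: set $w(C)=\infty$ when $C_x=0$.
\item \emph{Deletion} of $x$: set $w(C)=\infty$ when $C_x>0$.
\item \emph{Toll} $b\colon M\to\R_+$: add $\ip Cb$ to $w(C)$.
\end{itemize}
The usual work function $w_t$ arises by alternating relaxations to $M$ with requests.

Given prices $g\colon M\to\R$, the \emph{objective} is $f(C)=w(C)+\ip Cg$, and the \emph{leader} is its lexicographically first minimizer. If $g$ is $1$-Lipschitz, a relaxation does not change $\min f$. If $g$ is $\frac12$-Lipschitz, it does not change the set of minimizers either, so the leader stays in place.

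\begin{lemma}[Exchange]\label{lem:exchange}
If $f(A)$ and $f(B)$ are finite and $A_y>B_y$, then there is a point $z$ with $A_z<B_z$ and
\[f(A-y+z)+f(B+y-z)\le f(A)+f(B).\]
\end{lemma}
\begin{proof}
The value $f(C)$ is the minimum cost of an integral flow from $C(0)$ to $C$ in a layered network. Each relaxation contributes a layer of moves. Requests, deletions and tolls are lower bounds, upper bounds and costs on arcs, and prices are costs on the last arcs. Decompose the difference of optimal flows for $A$ and $B$ conformally into paths and cycles. One path joins the terminal $y$ to a terminal $z$ with $A_z<B_z$. Transfer one unit along this path from one flow to the other. On each arc, both new flows lie between the old ones, so they are feasible. Their total cost is unchanged.
\end{proof}

\paragraph{Events.} An \emph{event at $x$} replaces $f$ by $\tilde f(C)=f(C)+h(C_x)$, where $h$ is monotone with values in $[0,\infty]$ and $\tilde f\not\equiv\infty$. It is \emph{attracting} if $h$ is nonincreasing, and \emph{repelling} if $h$ is nondecreasing. Thus requests attract, while deletions and price increases repel. The \emph{gain} of the event is $G=\min\tilde f-\min f\ge0$.

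\begin{lemma}\label{lem:event}
Consider an event at $x$.
\begin{enumerate}[label=(\roman*),nosep]
\item If it is attracting, the leader only moves servers into $x$. If it is repelling, the leader only moves servers out of $x$. We call the other endpoints of these moves, with multiplicity, the \emph{partners}.
\item Suppose that $g$ is a Lipschitz function of a real parameter, on which $w$ and $h$ do not depend. Then so is $G$, and almost everywhere
\[\dot G=\pm\sum_{\text{partners }s}\big(\dot g(x)-\dot g(s)\big),\]
with sign $+$ for attracting events and $-$ for repelling events.
\item For a request at $x$, the gain is maximized over $1$-Lipschitz prices by $g=-c(x,\cdot)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $C$ and $\tilde C$ be the old and new leaders. Suppose that the event is repelling and $C_y>\tilde C_y$ for some $y\ne x$. Take $z$ from Lemma~\ref{lem:exchange}. The configuration $\tilde C+y-z$ has no more servers at $x$ than $\tilde C$, so
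$f(C-y+z)+\tilde f(\tilde C+y-z)\le f(C)+\tilde f(\tilde C)$.
Hence both modified configurations are minimizers. They differ from $C$ and $\tilde C$ by opposite vectors, so one of them is lexicographically earlier, a contradiction. In the attracting case, argue in the same way from $\tilde C_y>C_y$.

(ii) Each of $\min f$ and $\min\tilde f$ is a minimum of finitely many Lipschitz functions. Almost everywhere, its derivative equals that of any function attaining it. So $\dot G=\ip{\tilde C-C}{\dot g}$.

(iii) Move linearly from $g$ to $-c(x,\cdot)$. By (ii), each partner $s$ contributes $c(x,s)-g(x)+g(s)\ge0$ to the derivative.
\end{proof}

\paragraph{Warm-up: gains pay for movement.} With fixed prices, the gains of the requests telescope to at most $\OPT$ plus a constant. It therefore suffices to compare the expected movement in one step with the expected gain. Consider paging, and fix all prices except that of the requested page $x$. The gain is then $(g(x)-\theta)^+$ for some threshold $\theta$, and the leader moves when $g(x)>\theta$. If $g(x)$ is exponential with rate $\lambda$, this has probability at most $\lambda\,\E G$. Keeping $n$ such prices bounded calls for $\lambda\approx\log n$. The next section carries out this idea at all levels at once, with rates that sum to $O(\log n)$.

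\section{Static prices}\label{sec:static}
\begin{proof}[Proof of Theorem~\ref{th:static}]
We partition the space at each level and attach a random price to each cell. We then bound certain crossings between cells by the gain, and show that these crossings account for all movement. Write $m(x,R)=|B(x,R)|$.

\paragraph{Step 1: cells.} Fix a level $j$ and let $L=L_j$. While some point is unassigned, pick an unassigned \emph{center} $p$ maximizing $m(p,L)$, and let its cell $Y_p$ consist of the unassigned points of $B(p,3L)$. Centers are more than $3L$ apart, and $m(p,L)\ge m(y,L)$ for all $y\in Y_p$.

Let $\pi_p=m(p,L)/m(p,1000L)$, and call $p$ \emph{dominant} if $\pi_p>1/2$. Since the balls $B(p,L)$ are disjoint, two dominant centers are more than $999L$ apart.

\paragraph{Step 2: prices.} Set $a_p=0$ if $p$ is dominant. Otherwise draw $a_p\in[0,1]$ independently, with density proportional to $e^{-\lambda_pa}$, where $\lambda_p=2\ln(1/\pi_p)$. Define
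\[u_j(x)=\max_p\Big(a_p-\frac{2\,d(x,Y_p)}{L_j}\Big)\in[0,1],\qquad g=\frac1{2K}\sum_jL_j^\alpha u_j.\]
By~\eqref{eq:holder}, $g$ is $\frac12$-Lipschitz. So the leader does not move at relaxations, and it serves every request.

Almost surely a unique center attains $u_j(x)$, and we say that it \emph{wins} at $x$. The \emph{region} of $p$ is the set of points where it wins. If $p$ wins at $x$ then $Y_p$ meets $B(x,L/2)$, and therefore
\begin{equation}\label{eq:winner}
d(x,p)\le3.5L,\qquad m(p,L)\ge m(x,L/2).
\end{equation}

\paragraph{Step 3: one request.} Consider a request at $x$ with gain $G$, and a non-dominant center $p$. Let $\In_p$ and $\Out_p$ count the moves of this step that enter and leave the region of $p$. Fix all variables except $a=a_p$, and write $\lambda=\lambda_p$. Then $p$ wins at $x$ when $a$ exceeds some threshold $\theta$. Above the threshold $\Out_p=0$, and below it $\In_p=0$. By Lemma~\ref{lem:event}, $G'(a)=\frac{L^\alpha}{2K}(\In_p-\Out_p)$. Put
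\[\beta(a)=\frac{e^{\lambda a}-1}{e^\lambda-1},\qquad v(a)=\one[a>\theta]-\beta(a),\]
and integrate $\int_0^1vG'e^{-\lambda a}\,da$ by parts. We have $G\ge0$, $v(0)\ge0\ge v(1)$, and the only jump of $v$ is upward. So all boundary terms are nonpositive. Away from the jump,
\[\lambda v-v'=\lambda\one[a>\theta]+\frac{\lambda}{e^\lambda-1},\qquad\text{and}\qquad \frac{\lambda}{e^\lambda-1}\le e^{-\lambda/2}=\pi_p.\]
With $\beta_p=\beta(a_p)$, we obtain
\begin{equation}\label{eq:onecell}
\frac{L^\alpha}{2K}\,\E\big[(1-\beta_p)\In_p+\beta_p\Out_p\big]\le\E\big[G\cdot(\lambda_p\one[p\text{ wins at }x]+\pi_p)\big].
\end{equation}

We sum~\eqref{eq:onecell} over the set $\mathcal P$ of non-dominant centers within $452L$ of $x$. Let
\[\gamma_j=\ln\frac{m(x,1024L)}{m(x,L/2)}.\]
By~\eqref{eq:winner}, a winner has $\lambda_p\le2\gamma_j$. We claim that $\sum_{p\in\mathcal P}\pi_p\le2\gamma_j$ as well. The balls $B(p,L)$ for $p\in\mathcal P$ are disjoint subsets of $B(x,453L)$, and $\pi_p\le m(p,L)/m(x,453L)$. So the sum is at most $1$, which suffices if $\gamma_j\ge\ln2$.

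If $\gamma_j<\ln2$, let $q$ be the center of the cell containing $x$. Both $B(q,L)$ and $B(x,L/2)$ contain more than half of $B(x,1024L)$. Hence $q$ is dominant and $d(q,x)\le1.5L$. Every other center is farther than $1.5L$ from $x$, so its ball misses $B(x,L/2)$. The sum is then at most $1-e^{-\gamma_j}\le\gamma_j$, proving the claim.

Let $X_j$ be the total, over all requests, of $\sum_{p\in\mathcal P}\big((1-\beta_p)\In_p+\beta_p\Out_p\big)$. By~\eqref{eq:telescope} we have $\sum_j\gamma_j\le11\ln n$, and the gains sum to at most $\OPT+kD$. Therefore
\begin{equation}\label{eq:X}
\E\sum_jL_j^\alpha X_j\le88K\ln n\cdot(\OPT+kD).
\end{equation}

\paragraph{Step 4: all moves.} Fix the prices, and now let $\In_p$ and $\Out_p$ count moves over the whole sequence. The region of $p$ never changes, so $|\In_p-\Out_p|\le k$. For non-dominant $p$ this gives
\begin{equation}\label{eq:inout}
\In_p+\Out_p\le2\big((1-\beta_p)\In_p+\beta_p\Out_p\big)+k.
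\end{equation}
Let $N_j$ be the number of moves longer than $7L_j$. By~\eqref{eq:winner}, the endpoints of a move of length in $(7L_j,448L_j]$ have distinct winners, at most $455L_j$ apart. At least one of these is non-dominant. So the left sides of~\eqref{eq:inout} sum to at least $N_j-N_{j+6}$.

On the right side, the only moves not counted in $X_j$ leave the region of some $p$ for a request farther than $452L_j$ from $p$. Such moves are longer than $448L_j$. It follows that $N_j\le2X_j+3N_{j+6}+nk$. We multiply by $L_j^\alpha$ and sum over $j$. Since $3\cdot2^{-6\alpha}\le3/8$,
\[\frac58\sum_jL_j^\alpha N_j\le2\sum_jL_j^\alpha X_j+O(nkD).\]
Every move has length in $(7L_j,14L_j]$ for some level $j$, so the cost is at most $14\sum_jL_j^\alpha N_j$. The theorem follows from~\eqref{eq:X}.
\end{proof}

\section{Sites and flags}\label{sec:flags}
We turn to Theorem~\ref{th:main}. Fix a distribution over request sequences of length $T$, known to the algorithm, and let $Q=\E\,\OPT+kD$. This section builds two structures that can be computed online from the requests and the distribution.

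\subsection{Sites}
We first confine the problem to a changing set of \emph{sites}, each of which carries constant posterior mass. For each request sequence, fix an optimal offline solution with labeled servers. We give each of its servers a \emph{shadow}, which starts at the same point and always occupies a site. The initial set of sites $S_0$ is the support of $C(0)$. Let $\varepsilon=(1-\alpha)/6$. At time $t\ge1$ we do the following.
\begin{enumerate}[nosep]
\item While some site holds fewer than $\varepsilon$ shadows in expectation given $\rho(\le t)$, delete it and move its shadows to a nearest remaining site. Call the resulting set $S_t^-$ and the resulting configuration of shadows $Z_t^-$.
\item Put $S_t=S_t^-\cup\{\rho(t)\}$. Move the shadow of the offline server that serves $\rho(t)$ to $\rho(t)$, and call the resulting configuration $Z_t$.
\end{enumerate}
The last site is never deleted, since it would hold $k$ shadows. The sets $S_t^-$ and $S_t$ depend only on $\rho(\le t)$, whereas the shadows depend on the future. With $Z_0^-=Z_0=C(0)$, define
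\[\nu_t=\E\big[Z_t^-+Z_t\mid\rho(\le t)\big].\]
This measure has total mass $2k$ and gives mass at least $\varepsilon$ to every point of $S_t$.

Let $\Cost(Z)$ be the total cost of the shadows. Let $\Del$ be the sum, over all deletions, of the cost from the deleted site to the nearest remaining one.

\begin{proposition}\label{prop:sites}
We have $\E\,\Cost(Z)\lesssim Q$ and $\E\,\Del\lesssim Q$.
\end{proposition}
\begin{proof}
Write $\Cost(Z)=U+V$, where $U$ is paid at requests and $V$ at deletions. The sum of the costs between the offline servers and their shadows starts at zero, increases by at most $\OPT+V$ in total, and drops by the cost of each move counted in $U$. Hence $U\le\OPT+V$. The deletion rule gives $\E V\le\varepsilon\,\E\,\Del$. It now suffices to prove
\begin{equation}\label{eq:del}
\Del\le kD+\frac{3U}{1-\alpha},
\end{equation}
because these three inequalities imply $\E U\le2Q$.

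Regard a point that is deleted and later inserted again as a new site. The \emph{parent} of a non-initial site $y$ is the site from which a shadow came when $y$ was created. Let $\delta_y$ be the distance from $y$ to its parent, so that $\sum_y\delta_y^\alpha\le U$.

Fix any $L>0$, and let $N(L)$ be the number of sites that are farther than $3L$ from all remaining sites when they are deleted. The \emph{trail} of such a site $x$ consists of $x$ and its successive ancestors, for as long as they stay in $B(x,L)$.

These trails are disjoint. Indeed, suppose that $x$ is deleted before $x'$ and that both trails contain $y$. Along the line of descent from $y$ to $x'$, consecutive sites have overlapping lifetimes. So one of them is present just after $x$ is deleted. It lies within $L$ of $x'$, and hence within $3L$ of $x$, a contradiction.

At most $k$ trails contain an initial site. Every other trail leads out of its ball, so $\min\{1,\delta_y/L\}$ sums to at least $1$ over it. Therefore $N(L)\le k+\sum_y\min\{1,\delta_y/L\}$. Now~\eqref{eq:del} follows from
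\[\Del=3^\alpha\int_0^{d_{\max}/3}N(L)\,\alpha L^{\alpha-1}dL\qquad\text{and}\qquad\int_0^\infty\min\{1,\delta/L\}\,\alpha L^{\alpha-1}dL=\frac{\delta^\alpha}{1-\alpha}.\qedhere\]
\end{proof}

\subsection{Flags}
Next we mark the sites that hold a given share of the mass around them. Let $R_0=1$ and $R_i=2^{2^i}$ for $i\ge1$. Let $I$ be the least index with $R_I\ge16k/\varepsilon$. Then $I=O(\log\log k)$ and $\ln R_I=O(\log k)$.

There is one \emph{layer} $(j,i)$ for each level $j$ and each \emph{class} $i\in\{0,\dots,I\}$. When discussing one layer we write $L=L_j$ and $R=R_i$. The layer keeps a list of \emph{flags}, initially empty. A flag $p$ has a location and a height $H_p\in[0,2]$. Define
\[\psi(y)=\max_p\Big(H_p-\frac{d(y,p)}{4L}\Big)^+,\qquad\chi(y)=\min\{1,\psi(y)\},\]
where an empty maximum is $0$. A site $x\in S_t$ is \emph{eligible} for the layer at time $t$ if
\[\nu_t\big(B(x,128L)\setminus B(x,L)\big)\le\frac R8\,\nu_t\big(B(x,L)\big).\]
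In class $I$, every site is eligible. At each time $t\ge0$, while some eligible site $x$ has $\psi(x)<1$, we take the first one in a fixed order and perform an \emph{insertion} at $x$:
\begin{enumerate}[nosep]
\item Lower the height of every flag within $60L$ of $x$ by $2/R$, stopping at $0$. Add a new flag of height $2$ at $x$.
\item If $i\ge1$, toss a coin that shows heads with probability $1/R$. If it does, or if more than $2R^2$ flags lie within $20L$ of $x$, then \emph{purge}: remove all flags of height $0$ within $40L$ of $x$.
\end{enumerate}
Purges do not affect $\psi$, so the sequence of insertions does not depend on the coins.

Each layer at level $j$ gets the weight $A_j=L_j^\alpha/(12KI)$. We record the changes made at time $t$ in the function
\[b_t(y)=\sum_{j,i}A_j\sum_{\substack{\text{insertions in }(j,i)\\\text{at time }t}}\Big(|\Delta\psi(y)|+\one[\text{purge}]\cdot\one[d(x,y)\le50L_j]\Big),\]
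where $x$ is the location of the insertion and $\Delta\psi$ is the change that it causes.

\begin{proposition}\label{prop:flags}
The insertions at each time terminate, so that every eligible site has $\chi=1$. Moreover:
\begin{enumerate}[label=(\roman*),nosep]
\item In class $0$, flags of positive height are more than $60L$ apart.
\item In class $i\ge1$, every ball of radius $10L$ contains at most $2R^2$ flags.
\item $\E\sum_{t=1}^T\ip{\nu_t}{b_t}\lesssim Q$.
\end{enumerate}
\end{proposition}
\begin{proof}
Among the flags inserted in a set of diameter at most $60L$, only the last $R$ can have positive height. This proves (i). It also shows that after a purge at $x$, at most $R$ flags remain within $20L$ of $x$. Thus every insertion at $x$ ends with at most $2R^2$ flags within $20L$ of $x$. Applying this to the newest flag in a ball proves (ii).

We claim that, for a fixed request sequence, an insertion at $x$ purges with probability at most $2/R$. Consider all flags inserted so far in $B(x,20L)$, and suppose that there are more than $2R^2$ of them. If one of the $R^2$ immediately before the new flag tossed heads, then its purge left at most $R$ flags in this ball, and at most $R^2$ have been added since. The count therefore exceeds $2R^2$ with probability at most $(1-1/R)^{R^2}\le1/R$. This proves the claim.

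Now consider an insertion at $x$ at time $t$. Let $\mu=\nu_t(B(x,L))$ and $\Gamma=\ip{\nu_t}{\Delta\psi}$. On $B(x,L)$, the function $\psi$ rises from below $5/4$ to at least $7/4$. Elsewhere it falls by at most $2/R$, and only within $B(x,68L)$. By eligibility, the decreases have total $\nu_t$-weight at most $\mu/4$. Hence
\[\Gamma\ge\mu/4\ge\varepsilon/4\qquad\text{and}\qquad\ip{\nu_t}{|\Delta\psi|}\le3\Gamma.\]
Since $\ip{\nu_t}\psi\le4k$, the insertions terminate. Purges occur only when $R\ge4$, so the purge term has expected $\nu_t$-weight at most $\frac2R(1+\frac R8)\mu\le3\Gamma$.

Let $\Psi_t=\sum_{j,i}A_j\psi_{j,i}$ after the insertions of time $t$. Both $\Psi_t$ and $\Psi_{t-1}$ are functions of $\rho(\le t)$. Therefore
\[\E\sum_t\ip{\nu_t}{b_t}\le6\,\E\sum_t\ip{\nu_t}{\Psi_t-\Psi_{t-1}}=6\,\E\sum_t\ip{Z_t^-+Z_t}{\Psi_t-\Psi_{t-1}}.\]
By~\eqref{eq:holder}, each $\Psi_t$ is $1$-Lipschitz, and $0\le\Psi_t\lesssim D$. Summation by parts bounds the last sum by $2\,\Cost(Z)+O(kD)$. Proposition~\ref{prop:sites} now gives (iii).
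\end{proof}

\section{Moving prices}\label{sec:moving}
For $i\ge1$, let $\lambda_i=6\ln R_i$ and $\varphi_i(\xi)=\xi/(\lambda_i+\xi)$. Note that $\lambda_{i+1}=2\lambda_i$. Every flag $p$ of class $i\ge1$ receives a variable $\xi_p$, which it keeps for life. There is one further variable $\xi_*$. All these variables are independent exponentials of mean $1$, independent of the requests and the coins.

In a layer of class $i\ge1$, a point $z$ that has a flag within $9L$ is \emph{owned} by the oldest such flag on the list, denoted $o(z)$. Define
\[u_{j,i}(y)=\max_{z\text{ owned}}\Big(\varphi_i(\xi_{o(z)})-\frac{d(y,z)}{L_j}\Big)^+,\qquad u_{j,0}(y)=\varphi_I(\xi_*),\qquad P=\sum_{j,i}A_j\,\chi_{j,i}\,u_{j,i}.\]
Thus all layers of class $0$ share one variable. We write $P_t$ for the function $P$ after the insertions of time $t$.

\begin{lemma}\label{lem:prices}
For all values of the variables, $P_t$ is $\frac16$-Lipschitz and $|P_t-P_{t-1}|\le b_t$ pointwise.
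\end{lemma}
\begin{proof}
Each product $\chi u$ varies by at most $\min\{1,2\delta/L\}$ over a distance $\delta$, so the first claim follows from~\eqref{eq:holder}.

Consider the first part of an insertion, and a point $y$. The new flag acquires only unowned points. If $\chi(y)>0$ beforehand, then $y$ is within $8L$ of a flag, so all of $B(y,L)$ is already owned and $u(y)$ does not change. If $\chi(y)=0$ beforehand, the product starts at $0$. In both cases $\chi(y)u(y)$ changes by at most $|\Delta\psi(y)|$. The same holds in class $0$, where $u$ is constant.

A purge at $x$ leaves $\chi$ unchanged and alters ownership only within $49L$ of $x$. So it alters $u$ only within $50L$ of $x$, and by at most $1$.
\end{proof}

The bound $b_t$ does not depend on the variables $\xi$. We can therefore charge it as a toll while keeping the work function independent of them. The next proposition bounds the movement in a single event.

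\begin{proposition}[Stability]\label{prop:stability}
Fix the requests, the coins, a time $\tau$ and a site $x\in S_\tau$. Consider either an attracting event at $x$ with prices $g_0+P_\tau$, or a repelling event at $x$ with prices $g_0-P_\tau$. Suppose that $w$, $h$ and $g_0$ do not depend on the variables of $P_\tau$, and that $G\le\bar G$ for all values of these variables. Then
\[\E\sum_{\text{partners }s}c(x,s)\lesssim I\cdot\Big(\log k\cdot\E G+\frac{\bar G}k\Big).\]
\end{proposition}
\begin{proof}
Write $P=P_\tau$ and $\nu=\nu_\tau$. In both cases, Lemma~\ref{lem:event} gives $\dot G=\sum_s(\dot P(x)-\dot P(s))$ for the derivative in any one variable $\xi$. Fix the other variables. For a threshold $\theta\in[0,\infty]$ and a polynomial $v$ with nonnegative coefficients, integration by parts and $G\ge0$ give
\begin{equation}\label{eq:ibp}
\E\big[\one[\xi>\theta]\,v(\xi)\,\dot G\big]\le\E\big[\one[\xi>\theta]\,v(\xi)\,G\big].
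\end{equation}
We will also use
\begin{equation}\label{eq:phi}
\frac1{\varphi_i'(\xi)}=\frac{(\lambda_i+\xi)^2}{\lambda_i}\le4\lambda_i+4\xi^2\,\one[\xi>\lambda_i].
\end{equation}

Let $\gamma_j=\ln\big(\nu(B(x,128L_j))/\nu(B(x,L_j))\big)$. By~\eqref{eq:telescope}, $\sum_j\gamma_j\le7\ln(2k/\varepsilon)=O(\log k)$. Let $i(j)$ be the least class $i\ge1$ for which $x$ is eligible at level $j$. If $i(j)>1$, then $R_{i(j)-1}<8e^{\gamma_j}$. In all cases, therefore,
\begin{equation}\label{eq:class}
\lambda_{i(j)}\lesssim1+\gamma_j.
\end{equation}
Finally, let $N_j$ be the number of partners farther than $20L_j$ from $x$.

\paragraph{Step 1: one level.} Fix $j$ and a class $i\ge i(j)$, so that $\chi_{j,i}(x)=1$. Call a flag of this layer \emph{relevant} if it lies within $10L$ of $x$. The point $x$ is owned, so almost surely $u_{j,i}(x)$ is positive and is attained by a unique flag, which is relevant. We call it the winner.

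With the other variables fixed, a relevant flag $p$ wins when $\xi_p$ exceeds some threshold. In that range, the derivatives in $\xi_p$ satisfy $\dot P(x)=A_j\varphi_i'(\xi_p)$ and $\dot P(s)\le\dot P(x)$ for all $s$. Moreover $\dot P(s)=0$ when $d(x,s)>20L$. Hence $\dot G\ge A_j\varphi_i'(\xi_p)N_j$.

Say that the layer \emph{overflows} if some relevant flag has $\xi_p>\lambda_i$. By Proposition~\ref{prop:flags}(ii), this has probability at most $2R_i^2R_i^{-6}\le R_i^{-3}$. Let $i^*=i^*(j)$ be the first class in $\{i(j),\dots,I-1\}$ that does not overflow, or $I$ if there is none. The indicator of $i^*\ge i$ does not depend on the variables of class $i$.

For $i<I$, apply~\eqref{eq:ibp} with $v=4\lambda_i$ to each relevant flag, multiply by this indicator and sum over the flags. By~\eqref{eq:phi},
\[A_j\,\E\big[N_j\one[i^*=i]\big]\le4\lambda_i\,\E\big[G\,\one[i^*\ge i]\big].\]
For $i=I$, take $v=1/\varphi_I'$ instead. This gives the same inequality with an extra term $\E[G\,e_j]$ on the right, where $e_j=4\sum_p\xi_p^2\one[\xi_p>\lambda_I]$ is summed over the relevant flags of class $I$. Adding over all classes,
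\begin{equation}\label{eq:level}
A_j\,\E N_j\le\E\big[G\cdot(8\lambda_{i^*(j)}+e_j)\big],\qquad\text{where}\quad\E e_j\lesssim R_I^2\lambda_I^2e^{-\lambda_I}\lesssim k^{-3}.
\end{equation}

\paragraph{Step 2: heavy levels.} There are too many levels to add up~\eqref{eq:level} over all of them. Call $j$ \emph{heavy} if $x$ is eligible for the layer $(j,0)$, and \emph{light} otherwise. A light level has $\gamma_j\ge\ln(9/8)$, so there are $O(\log k)$ light levels. Define
\[\sigma_l=\sum_{\text{light }j\ge l}2^{-(1-\alpha)(j-l)}.\]
Then $\sigma_l\le\bar\sigma:=1/(1-2^{\alpha-1})$ and $\sum_l\sigma_l=O(\log k)$.

For a partner $s$, let $l$ be the level with $20L_l<d(x,s)\le40L_l$, and consider
\[\Theta(s)=\sum_jA_j\big(\chi_{j,0}(x)-\chi_{j,0}(s)\big).\]
If $j$ is heavy then $\chi_{j,0}(x)=1$, so its term is nonnegative. If $l$ itself is heavy, its term equals $A_l$. Indeed, a flag of positive height lies within $4L_l$ of $x$. A flag of positive height within $8L_l$ of $s$ would be a different one, at most $52L_l$ away from it, which Proposition~\ref{prop:flags}(i) excludes.

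If $j$ is light, its term is at least $-A_j$ when $j\le l$. When $j>l$, it is at least $-A_j\,d(x,s)/(4L_j)\ge-10A_l2^{-(1-\alpha)(j-l)}$. Since $\sigma_l\ge1$ when $l$ is light, we conclude in all cases that
\[A_l\le\Theta(s)+11\sum_{j\le l}\sigma_jA_j.\]
The partner $s$ is counted in $N_j$ exactly when $j\le l$, and $c(x,s)\lesssim I\,A_l$. Therefore
\begin{equation}\label{eq:split}
\sum_sc(x,s)\lesssim I\cdot\Big(\sum_s\Theta(s)+11\sum_j\sigma_jA_jN_j\Big).
\end{equation}
The derivative of $G$ in $\xi_*$ is $\varphi_I'(\xi_*)\sum_s\Theta(s)$. So~\eqref{eq:ibp}, with $\theta=0$ and $v=1/\varphi_I'$, gives
\begin{equation}\label{eq:global}
\E\sum_s\Theta(s)\le\E\big[G\cdot(4\lambda_I+e_*)\big],\qquad\text{where}\quad e_*=4\xi_*^2\one[\xi_*>\lambda_I].
\end{equation}

\paragraph{Step 3: adding up.} Let $Y_j=\lambda_{i^*(j)}\one[i^*(j)>i(j)]$. Put $Y=\sum_j\sigma_jY_j$ and $\mathrm{Err}=e_*+\sum_j\sigma_je_j$. By~\eqref{eq:class}, $\sum_j\sigma_j\lambda_{i(j)}=O(\log k)$. Combining~\eqref{eq:level}, \eqref{eq:split} and~\eqref{eq:global},
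\[\E\sum_sc(x,s)\lesssim I\cdot\E\big[G\cdot(\log k+Y+\mathrm{Err})\big].\]
Here $\E\,\mathrm{Err}\lesssim1/k$. For $i>i(j)$, the event $i^*(j)=i$ requires an overflow in class $i-1$, so it has probability at most $R_{i-1}^{-3}=R_i^{-3/2}$. Hence
\[\E\,e^{Y_j/8}\le1+\sum_{i\ge2}R_i^{-3/4}\le2.\]
The variables $Y_j$ are independent. By Jensen's inequality, $\E\,e^{Y/(8\bar\sigma)}\le\prod_j2^{\sigma_j/\bar\sigma}=k^{O(1)}$. It follows that $\E(Y-a\log k)^+\lesssim1/k$ for some constant $a$ depending only on $\alpha$. We finish with the pointwise bound
\[G\cdot(Y+\mathrm{Err})\le a\log k\cdot G+\bar G\cdot\big((Y-a\log k)^++\mathrm{Err}\big).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We give an algorithm for the fixed distribution, bound its gains, and then remove the distribution.

\paragraph{Step 1: the algorithm.} Let $P^1,P^2,P^3$ be three copies of $P$, with the same flags and independent variables. The prices are $g_t=P_t^1-P_t^2-P_t^3$, which are $\frac12$-Lipschitz by Lemma~\ref{lem:prices}. Time $t\ge1$ starts with the prices $g_{t-1}$ and with a work function that has just been relaxed to $S_{t-1}$. We follow the leader through these operations.
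\begin{enumerate}[label=(\alph*),nosep]
\item Delete the sites of $S_{t-1}\setminus S_t^-$, in the order of Section~\ref{sec:flags}.
\item For $q=1,2,3$ in turn, and for each $x\in S_t^-$ in turn, increase the price of $x$ by
\[b_t(x)\pm\big(P_t^q(x)-P_{t-1}^q(x)\big)\in[0,2b_t(x)],\]
with the sign that $P^q$ has in $g$. The resulting objective is the one with prices $g_t$ after a toll of $3b_t$, and we regard it as such from now on.
\item Relax to $S_t$, apply the request $\rho(t)$, and relax to $S_t$ again.
\end{enumerate}
The leader does not move at relaxations, so it ends in a configuration containing $\rho(t)$. All operations depend only on $\rho(\le t)$ and on the algorithm's own randomness.

Each movement occurs in an event to which Proposition~\ref{prop:stability} applies, once we condition on two of the three copies. For a deletion we use $P^2_{t-1}$. For a price increase we use $P^3_{t-1}$ if $q\le2$, and $P^2_t$ if $q=3$. In both cases the increase does not depend on the copy used, and $x\in S_{t-1}\cap S_t$. For the request we use $P^1_t$. The expected cost is therefore at most a constant times
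\begin{equation}\label{eq:total}
I\log k\cdot\E\sum_{\text{events}}G+\frac Ik\cdot\E\sum_{\text{events}}\bar G,
\end{equation}
where the bounds $\bar G$ are chosen in Step 3.

\paragraph{Step 2: the gains.} The shadows avoid deleted sites and serve all requests. So the final work function satisfies
\[w(Z_T)\le W:=\Cost(Z)+3\sum_t\ip{Z_t^-}{b_t}.\]
The toll $b_t$ depends only on $\rho(\le t)$ and the coins, so $\E\ip{Z_t^-}{b_t}\le\E\ip{\nu_t}{b_t}$. Propositions~\ref{prop:sites} and~\ref{prop:flags} give $\E W\lesssim Q$. The gains telescope to at most $W+kD$, and hence $\E\sum G\lesssim Q$.

\paragraph{Step 3: the worst-case gains.} Just before a deletion, the work function is $1$-Lipschitz on the configurations supported in the current set of sites. Moving the servers on $x$ to a nearest remaining site $y$ shows that we may take $\bar G=2k\,c(x,y)$. These bounds sum to $2k\,\Del$.

For a price increase at $x$ we take $\bar G=2k\,b_t(x)$. Since $\nu_t$ gives mass at least $\varepsilon$ to each site, these bounds sum to at most $(6k/\varepsilon)\sum_t\ip{\nu_t}{b_t}$.

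For a request we take the gain under the prices $-c(\rho(t),\cdot)$, which is valid by Lemma~\ref{lem:event}(iii). To add these up we follow~\cite{KP}. Let $z_1,\dots,z_k$ be the current positions of the shadows, and let
\[\Phi=\sum_{a=1}^k\min_C\big(w(C)-\ip C{c(z_a,\cdot)}\big).\]
Relaxations leave each term unchanged, and no other operation on $w$ decreases any term. We apply each request after a shadow has moved to it, so that $\Phi$ increases by at least $\bar G$. A move of a shadow changes $\Phi$ by at most $k$ times its cost. Initially $\Phi\ge-k^2D$, and finally $\Phi\le kW$. So the bounds for the requests sum to at most $kW+k\,\Cost(Z)+k^2D$.

Altogether $\E\sum\bar G\lesssim kQ$. By~\eqref{eq:total}, the expected cost is at most $\kappa\,(\E\,\OPT+kD)$, where $\kappa=O(I\log k)=O(\log k\log\log k)$ depends only on $k$ and $\alpha$.

\paragraph{Step 4: removing the distribution.} For a fixed $T$, consider the finite game between a deterministic online algorithm and a request sequence of length $T$, in which the algorithm loses its cost minus $\kappa\cdot\OPT$. We have shown that against every distribution, some algorithm has expected loss at most $\kappa kD$. By the minimax theorem, one randomized algorithm has expected cost at most $\kappa\,(\OPT+kD)$ on every sequence of length $T$. The bound extends to shorter sequences, since repeating the last request does not change $\OPT$.

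Deterministic online algorithms form a countable product of finite sets, so the distributions over them are weakly sequentially compact. The cost on a fixed request sequence is a continuous function on this product. Any limit point of our algorithms as $T\to\infty$ therefore satisfies the bound on all finite sequences.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BBMN} N.~Bansal, N.~Buchbinder, A.~Madry and J.~Naor. A polylogarithmic-competitive algorithm for the $k$-server problem. \emph{J. ACM} 62(5), 2015.
\bibitem{BBN} N.~Bansal, N.~Buchbinder and J.~Naor. A primal-dual randomized algorithm for weighted paging. \emph{J. ACM} 59(4), 2012.
\bibitem{BCR} S.~Bubeck, C.~Coester and Y.~Rabani. The randomized $k$-server conjecture is false! \emph{STOC}, 2023.
\bibitem{BCLLM} S.~Bubeck, M.~B.~Cohen, Y.~T.~Lee, J.~R.~Lee and A.~Madry. $k$-server via multiscale entropic regularization. \emph{STOC}, 2018.
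\bibitem{CC} C.~Coester and R.~Cosson. Randomized $k$-server in polynomial time. arXiv:2605.01497, 2026.
\bibitem{CKZ} C.~Coester, E.~Koutsoupias and M.~Zbysi\'nski. The $k$-server conjecture is true. arXiv:2609.15979, 2026.
\bibitem{FRT} J.~Fakcharoenphol, S.~Rao and K.~Talwar. A tight bound on approximating arbitrary metrics by tree metrics. \emph{J. Comput. Syst. Sci.} 69(3), 2004.
\bibitem{FKL} A.~Fiat, R.~Karp, M.~Luby, L.~McGeoch, D.~Sleator and N.~Young. Competitive paging algorithms. \emph{J. Algorithms} 12(4), 1991.
\bibitem{Han} J.~Hannan. Approximation to Bayes risk in repeated play. \emph{Contributions to the Theory of Games} III, 1957.
\bibitem{KV} A.~Kalai and S.~Vempala. Efficient algorithms for online decision problems. \emph{J. Comput. Syst. Sci.} 71(3), 2005.
\bibitem{KP} E.~Koutsoupias and C.~Papadimitriou. On the $k$-server conjecture. \emph{J. ACM} 42(5), 1995.
\bibitem{KLMN} R.~Krauthgamer, J.~R.~Lee, M.~Mendel and A.~Naor. Measured descent: a new embedding method for finite metrics. \emph{Geom. Funct. Anal.} 15(4), 2005.
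\bibitem{Lee} J.~R.~Lee. Fusible HSTs and the randomized $k$-server conjecture. \emph{FOCS}, 2018. The main claim was later withdrawn and is not used here.
\bibitem{MMS} M.~Manasse, L.~McGeoch and D.~Sleator. Competitive algorithms for server problems. \emph{J. Algorithms} 11(2), 1990.
\bibitem{MPX} G.~Miller, R.~Peng and S.~C.~Xu. Parallel graph decompositions using random shifts. \emph{SPAA}, 2013.
\bibitem{MG} J.~Misra and D.~Gries. Finding repeated elements. \emph{Sci. Comput. Program.} 2(2), 1982.
\bibitem{Mur} K.~Murota. \emph{Discrete Convex Analysis}. SIAM, 2003.
\bibitem{OAI} OpenAI. Squared-logarithmic randomized $k$-server on arbitrary metrics. Preprint, \url{github.com/openai/math}, September 2026.
\end{thebibliography}

\end{document}
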